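# Quantum percolation in 3d: density of states, localization and the mobility edge near the band edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two features of the phase diagram of quantum site percolation, so far inferred from simulations, are proved. First, for every occupation probability $p<1$ the spectrum near the band edges is pure point, also on the infinite cluster. In three dimensions the mobility edge obeys $p_c^Q(E)\ge 1-(0.2527\ldots+o(1))(6-|E|)$ as $|E|\to6$. It therefore exceeds the classical threshold there and tends to one. Second, the density of states has a continuous part for every $p$ above the classical threshold, in every dimension $d\ge2$. This answers a question of Bordenave, Sen and Virág. The work is analytic and gives no new estimate of the critical exponent.

## I. Introduction

Disorder can turn a metal into an insulator through interference alone [1]. The simplest model in which the disorder is purely structural is quantum percolation [2,3]. Each site of $\mathbb Z^d$ is occupied independently with probability $p$, and an electron hops between occupied neighbors. If $X$ is the occupied set and $A$ is the adjacency operator of the lattice, the Hamiltonian is

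$$H=H_X,\qquad H_S=1_SA1_S\ \text{ on }\ell^2(S).$$

The lattice is bipartite, so the sign of the hopping is immaterial and the spectrum is symmetric. Above the classical threshold $p_c^C$ there is an infinite cluster, whose spectrum fills $[-2d,2d]$. We define the mobility edge $p_c^Q(E)$ as the infimum of those $p$ for which $E$ lies in the almost sure continuous spectrum of $H$.

Ujfalusi and Varga [4] computed this curve for $d=3$ and $|E|\le4.1$. They obtained the critical exponent $\nu=1.622\pm0.035$, in agreement with Travěnec [5]. Two parts of their picture were conjectural: that the curve tends to one at the band edge, and that the density of states (DOS) has a continuous part besides its peaks.

Rigorous results cover neighboring models. For a *finite* binary potential, localization near the band edge was proved in the continuum [6], on $\mathbb Z^2$ [7], on $\mathbb Z^3$ [8], and recently on every $\mathbb Z^d$ [9]. These proofs rest on unique continuation. That principle fails for vacancies, which produce finitely supported eigenfunctions. Reference [10] notes that localization had not been proved in the percolating regime, and we know of no later proof on $\mathbb Z^d$. On regular trees, absolutely continuous spectrum is absent slightly above the classical threshold [11]. A continuous part of the DOS was established for $\mathbb Z^2$ and for trees by Bordenave, Sen and Virág [12], who asked whether it exists on every $\mathbb Z^d$.

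We prove the following.

**Theorem 1.** (a) *Let $d\ge2$ and $0<\varepsilon<1$. There is $\gamma>0$ such that, for each $p\le1-\varepsilon$, the spectrum of $H$ in $\{|E|>2d-\gamma\}$ is almost surely pure point. The eigenfunctions with transcendental eigenvalues in this range decay exponentially.*

(b) *Let $d=3$ and $0<\theta<1$. For all sufficiently small $\varepsilon$ one may take $\gamma=(1-\theta)\varepsilon/g_0$, where*

$$g_0=\int_{[-\pi,\pi]^3}\frac{d^3k}{(2\pi)^3}\,\frac1{6-2\sum_i\cos k_i}=0.2527\ldots$$

**Theorem 2.** *For site or bond percolation on $\mathbb Z^d$ with $d\ge2$ and $p>p_c^C$, the DOS has a nonzero continuous part.*

Section II collects the background. Theorem 2 is proved in Sec. III and Theorem 1 in Sec. IV. Section V compares the resulting mobility edge with the numerical one, and Sec. VI is a summary.

## II. Theoretical background

### A. Density of states

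The DOS is the measure $\varrho(\cdot)=\mathbb E\langle\delta_0,1_{(\cdot)}(H)\delta_0\rangle$, of total mass $p$ in the site model. Its atoms come from finitely supported "molecular" states [3,13], whose energies are algebraic numbers.

We quote two facts [14,15]. At any fixed energy, the eigenspace of $H$ is almost surely spanned by molecular states. This describes the algebraic eigenvalues in Theorem 1. Also, if $m_\lambda$ is the multiplicity of $\lambda$ for $H_{X\cap\Lambda}$, then along growing cubes

$$m_\lambda/|\Lambda|\to\varrho(\{\lambda\})\quad\text{almost surely.}\tag{1}$$

For $p<p_c^C$ the DOS is purely atomic, so the threshold in Theorem 2 is exact.

### B. Green's functions

Distances $|a-a'|$ are in the maximum norm, and $\partial D$ is the set of sites outside $D$ with a neighbor in $D$. For finite $S$, let $G_S=(E-H_S)^{-1}$, extended by zero outside $S$.

Minors of $G_S$ are rational functions of $E$ with rational coefficients. At a transcendental $E$, therefore, $G_S$ exists and a minor vanishes only if it vanishes identically. For $S=S_1\sqcup S_2$ and $y\in S$, Schur's formula gives

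$$(1_{S_2}G_S1_{S_2})^{-1}=E-H_{S_2}-1_{S_2}AG_{S_1}A1_{S_2},\tag{2}$$

$$G_{S\setminus y}=G_S-\frac{G_S\delta_y\delta_y^TG_S}{G_S(y,y)}.\tag{3}$$

For large $E$ we have $G_S=\sum_jE^{-j-1}H_S^j$, and all coefficients are nonnegative. Hence

$$G_S(a,a')\text{ has a zero of order exactly }\operatorname{dist}_S(a,a')+1\text{ at }E=\infty,\tag{4}$$

where $\operatorname{dist}_S$ is the graph distance in $S$. If the two sites are not connected, $G_S(a,a')=0$.

## III. The continuous part of the density of states

As in Ref. [12], we bound multiplicities using minors that connect opposite faces of a box. There, planarity prevents the minors from vanishing. Here we show that vanishing would determine the lengths of many independent dangling chains. Such chains act as random potentials, a device also used in Refs. [11,16].

We may assume $p_c^C<p<1$, since $p=1$ is trivial.

### A. Tails and markers

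We need one fact about supercritical percolation [17,18].

**(P)** There is $\kappa=\kappa(p,d)$ with the following property. With probability tending to one as $s\to\infty$, any two sites of $[-3s,3s]^d$ lying in clusters of diameter at least $3s$ are joined by an occupied path of length at most $\kappa s$.

Choose an integer $K=K(\kappa,d)$ such that every finite set of lattice edges has a subset, containing at least a fraction $1/K$ of it, whose members are more than $2\kappa+20$ apart. Put $q=60^{4K}$.

Tile the lattice by *slots*, which are cubes of side $q+3$. In each slot fix a site $v$ in the interior of a face, let $e$ be the inward direction, and put $J=\{v+e,\dots,v+(q+1)e\}$. The slot *carries a tail* if:

- $v$ and $v+e$ are occupied;
- exactly one site of $J$ is empty;
- all sites of $\partial J$ other than $v$ are empty.

A chain of $j\in\{1,\dots,q\}$ sites then dangles from the *base* $v$, and the rest of $J$ is disconnected from it. In the bond model, require instead that exactly one bond inside $J$ is missing and that $\{v,v+e\}$ is the only bond leaving $J$. Nothing else changes.

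The *skeleton* is $X$ with the segments $J$ of the tail-carrying slots removed. Let $\mathcal F$ be the $\sigma$-algebra generated by the skeleton and the set of these slots. Given $\mathcal F$, the tail lengths are independent and uniform.

By (2), eliminating a tail of length $j$ produces a potential $t_j(E)$ at its base. This rational function has exactly $j$ poles. So $t_1(E),\dots,t_q(E)$ are distinct for transcendental $E$.

Group the slots into cubic *blocks* of side $s$. The *marker* of a block is its first base whose skeleton cluster has diameter at least $3s$, if there is one. An edge between adjacent blocks is *good* if both blocks have markers, joined by an occupied path of length at most $\kappa s$. Markers and goodness are $\mathcal F$-measurable. Edges more than $2\kappa+20$ blocks apart are good independently.

By a finite modification of the configuration, a given slot has positive probability of carrying a tail whose base is in the infinite cluster. By ergodicity, a block contains such a base with probability tending to one as $s\to\infty$. Using (P), we fix $s$ so large that each edge is bad with probability at most $24^{-2K}$.

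### B. The number of open channels

Take a cube of $n^d$ blocks, and let $\Lambda$ be this cube enlarged on all sides by $\lceil\kappa\rceil+1$ blocks. Let $\mathcal L$ and $\mathcal R$ be the sets of markers in the first and last of its $n$ layers. Fix a transcendental $E$ and write $G=G_{X\cap\Lambda}$.

**Proposition 3.** *With probability at least $1-4\cdot2^{-n^{d-1}}$, the rank $r$ of $G_{\mathcal R\mathcal L}$ exceeds $n^{d-1}/8K$.*

*Proof.* Consider the waves emitted at $\mathcal L$ that do not reach $\mathcal R$:

$$\mathcal N=\{Gf:\ \operatorname{supp}f\subset\mathcal L,\ (Gf)|_{\mathcal R}=0\}.$$

Call a site *lit* if some $u\in\mathcal N$ is nonzero there. Label the first layer of blocks $+$ and the last layer $-$. Label any other block $+$ if it has a lit marker, and $-$ otherwise.

*Step 1: barriers.* Cut the cube into $n^{d-2}$ planar slices, each joining the first layer to the last. A *barrier* consists of one self-avoiding dual path in each slice, separating these two layers. Its length $b$ is the number of edges it crosses, so $b\ge n^{d-1}$. There are at most $n^{n^{d-2}}3^b\le6^b$ barriers of length $b$. By planar duality, some barrier crosses only edges between a $+$ block and a $-$ block.

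The probability that some barrier has at least half of its edges bad is at most

$$\sum_{b\ge n^{d-1}}6^b\,2^b\,(24^{-2K})^{b/2K}\le2\cdot2^{-n^{d-1}}.$$

Exclude this event, and suppose that $r\le n^{d-1}/8K$.

*Step 2: a rigid pattern.* By (4), $G_{\mathcal L\mathcal L}$ is invertible. The restrictions of $\mathcal N$ to $\mathcal L$ thus form a subspace of codimension $r$, so at most $r$ markers of $\mathcal L$ are unlit. Each first-layer block has at most one edge to a $-$ block. Hence the barrier of Step 1 crosses at least $b/2-r$ good edges that join a lit marker $v_i$ to an unlit marker $z_i$.

Keep a fraction $1/K$ of these edges, pairwise more than $2\kappa+20$ blocks apart, and set $V=\{v_i\}$, $Z=\{z_i\}$. In the graph $X\cap\Lambda$,

$$\operatorname{dist}(z_i,v_i)\le\kappa s<\operatorname{dist}(z_i,v_j)\qquad(i\ne j).$$

By (4), the diagonal term of $\det G_{ZV}$ dominates all other terms at infinity. So $G_{ZV}$ is invertible.

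Since $Z$ is unlit, $G_{\mathcal R\cup Z,\mathcal L}$ still has rank $r$. The columns of $G_{\mathcal R\cup Z,V}$ are independent. We can therefore choose $V'\subset V$ whose columns are independent modulo the range of $G_{\mathcal R\cup Z,\mathcal L}$, with

$$|V'|\ge\frac{b/2-r}K-r\ge\frac b{4K}.$$

In particular $V'\cap\mathcal L=\emptyset$. Define

$$\mathcal U=\{u:\ (E-H_{X\cap\Lambda})u=0\text{ off }\mathcal L\cup V',\ \ u|_{\mathcal R\cup Z}=0\}.$$

By the choice of $V'$, no $u\in\mathcal U$ has a source on $V'$. Consequently

$$\mathcal U=\mathcal N,\quad\text{and every site of }V'\text{ is lit.}\tag{5}$$

*Step 3: the probability of a pattern.* Condition on $\mathcal F$, fix a pair $(V',Z)$, and condition also on all tail lengths outside $V'$. Eliminate the tails, so that $\mathcal U$ becomes a space of functions on the skeleton. This space is now fixed, because the equations at $V'$ are not imposed.

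Suppose (5) holds. For each $v\in V'$ choose $u\in\mathcal U$ with $u(v)\ne0$. Since $u\in\mathcal N$, the equation at $v$ does hold. The potential at $v$ must then equal

$$E-\frac1{u(v)}\sum_{y\sim v,\ y\in\text{skeleton}}u(y).$$

This determines the tail length at every $v\in V'$. So (5) has conditional probability at most $q^{-|V'|}$.

A barrier of length $b$ gives rise to at most $5^b$ pairs $(V',Z)$. Indeed, each edge is either unused, or used with one of two orientations and with its $+$ end inside or outside $V'$. The total probability is at most

$$\sum_{b\ge n^{d-1}}30^bq^{-b/4K}\le2\cdot2^{-n^{d-1}}.\qquad\blacksquare$$

### C. Proof of Theorem 2

Take a nonzero $r\times r$ minor of $G_{\mathcal R\mathcal L}$ and regard it as a rational function of the energy. By (4), it has a zero of order at least $r(n-2)s$ at infinity. It therefore has at least that many poles, counted with order.

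The residue of $G$ at an eigenvalue $\lambda$ has rank $m_\lambda$, so the pole of the minor there has order at most $\min(r,m_\lambda)$. For every finite set $\mathcal A$ of energies it follows that

$$\sum_{\lambda\notin\mathcal A}m_\lambda\ge r\big[(n-2)s-|\mathcal A|\big].$$

Divide by $|\Lambda|$ and let $n\to\infty$. Proposition 3 and (1) give

$$\varrho(\mathbb R\setminus\mathcal A)\ge\frac1{8Ks^{d-1}}.$$

The bound does not depend on $\mathcal A$, so it is a lower bound on the mass of the continuous part. $\blacksquare$

## IV. Multiscale analysis for the quantum percolation model

We use the multiscale geometry of Fröhlich and Spencer [19] and keep a supply of free sites, as in Ref. [6]. Removing resonant levels one at a time follows an idea of Imbrie [20], whose potentials take many values. Adaptive exposure of binary disorder also appears in Refs. [9,21].

The new point is to count a resonance only if it is visible on the boundary of a growing domain. Molecular states then drop out, and unique continuation is not needed.

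### A. The initial scale

We may assume $p\ge1/2d$, since otherwise all clusters are finite. Fix $\theta\in(0,1/4)$ and remove sites in two rounds.

1. Each site is removed with probability $\varepsilon_1=(1-\theta)\varepsilon$, leaving a set $W$.
2. Each site of $W$ is kept with probability $p_2=p/(1-\varepsilon_1)$, leaving $X$.

Then $p_2\ge1/2d$ and $1-p_2\ge\theta\varepsilon$.

**Lemma 4.** *There are $\gamma>0$, $\sigma\in(0,1]$, an arbitrarily large integer $\ell_0$ and a random set $Z_0\subset W$ such that:*

1. *$H_S\le2d-\gamma-\sigma$ for every $S\subset W\setminus Z_0$;*
2. *the event $a\in Z_0$ depends only on $W$ within distance $\ell_0$ of $a$, and has probability at most $\ell_0^{-11d(d+1)}$;*
3. *both $m:=\sigma/8d$ and $\theta\varepsilon$ are at least $\ell_0^{-1/2}$.*

*For $d=3$ and small $\varepsilon$ one may take $\gamma=(1-4\theta)\varepsilon/g_0$ and $\ell_0=\lceil\varepsilon^{-3}\rceil$.*

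*Proof.* Tile the lattice by cubes $Q$ of side $s$. We will declare some cubes bad, and $Z_0$ will be the part of $W$ in bad cubes.

Let $\mathcal E_Q(\psi)$ be the sum of $(\psi(a)-\psi(a'))^2$ over the edges of $Q$, and let $\bar\psi$ be the mean of $\psi$ on $Q$. For $\psi$ supported in $S$,

$$\langle\psi,(2d-H_S)\psi\rangle\ge\sum_Q\mathcal E_Q(\psi),\qquad\|\psi-\bar\psi\|_Q^2\le\tfrac14s^2\mathcal E_Q(\psi).$$

The second bound is the Poincaré inequality. It suffices to prove $\mathcal E_Q(\psi)\ge(\gamma+\sigma)\|\psi\|_Q^2$ on good cubes, for $\psi$ vanishing outside $W$.

For general $d$, call $Q$ good if at least $\varepsilon_1s^d/2$ of its sites lie outside $W$. Then $\|\psi-\bar\psi\|_Q^2\ge\varepsilon_1s^d\bar\psi^2/2$, which gives $\|\psi\|_Q^2\le s^2\mathcal E_Q(\psi)/\varepsilon_1$. A cube is bad with probability at most $e^{-\varepsilon_1s^d/8}$. Take $\gamma=\sigma=\varepsilon_1/2s^2$ and $\ell_0=s^5$, with $s$ large.

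For the sharper statement in $d=3$ we use the capacity of a vacancy, as in the crushed-ice problem [22]. Put

$$s=\lceil\varepsilon^{-2/5}\rceil,\qquad R=\lceil\varepsilon^{-3/10}\rceil,\qquad n=\lceil(1-2\theta)\varepsilon s^3\rceil.$$

Call $Q$ good if it contains $n$ disjoint cubes of radius $R$ centered at sites outside $W$.

To estimate the probability, scan the sites of $Q$ farther than $R$ from its complement. Select each one that lies outside $W$, skipping sites within $2R$ of an earlier selection. Before $n$ selections are made, only $O(nR^3)=o(s^3)$ sites are skipped. A bad cube thus requires fewer than $n$ successes in $(1-o(1))s^3$ independent trials of probability $(1-\theta)\varepsilon$. This has probability at most $\exp(-c_\theta\varepsilon^{-1/5})$.

The lattice Green's function satisfies $(6-A)\mathcal G=\delta_0$ and $\mathcal G(0)=g_0$. It is $O(|a|^{-1})$, with nearest-neighbor differences $O(|a|^{-2})$ [23]. Let $h(a)=\chi(a/R)\mathcal G(a)$, where $\chi$ is smooth, equals one near the origin, and is supported in $[-\frac12,\frac12]^3$. Then

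$$(6-A)h=\delta_0-\mu,\qquad\sum_a\mu(a)=1,\qquad|\mu|\le CR^{-3},$$

and the Dirichlet energy of $h$ is $\langle h,\delta_0-\mu\rangle=g_0+O(1/R)$.

Let $\mu_v$ be $\mu$ translated to a selected center $v$. Since $\psi(v)=0$, summation by parts bounds $\langle\mu_v,\psi\rangle^2$ by $g_0+o(1)$ times the energy of $\psi$ in the cube around $v$. Write $\bar\psi=\langle\mu_v,\psi\rangle-\langle\mu_v,\psi-\bar\psi\rangle$ and take the $\ell^2$ norm over the $n$ centers:

$$\sqrt n\,|\bar\psi|\le\Big(\sqrt{g_0+o(1)}+CR^{-3/2}s\Big)\sqrt{\mathcal E_Q(\psi)}.$$

Here $R^{-3/2}s\to0$ and $s^2=o(1/\varepsilon)$. Hence $\mathcal E_Q(\psi)\ge(1-3\theta)(\varepsilon/g_0)\|\psi\|_Q^2$ for small $\varepsilon$. Take $\sigma=\theta\varepsilon/g_0$. $\blacksquare$

### B. Freezing resonant regions

Until Sec. IV F, fix a finite cube $\Lambda$ and a transcendental energy $E\in I=(2d-\gamma,2d)$. Replace $W$, $X$ and $Z_0$ by their intersections with $\Lambda$. The inequalities below hold once $\ell_0$ exceeds a constant depending only on $d$. The symbol $\operatorname{poly}(\ell)$ stands for a power of $\ell$ whose exponent depends only on $d$.

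Let $\ell_{k+1}=\ell_k^{11d}$. At stage $k$ write

$$\ell=\ell_k,\quad M=\ell^{d+1},\quad n=\ell^{3d+3}+1,\quad r=\ell^{6d},\quad\Delta=\ell^{9d},\quad\eta=e^{-\ell}.$$

We construct a decreasing sequence of *active* sets $Z_k$ and an increasing sequence of *frozen* sets $F_k$, starting from $F_0=\emptyset$. Sites outside $F_k$ are *free*.

Split $F_k$ into *pieces* by linking sites at distance at most $4$. Split $Z_k$ into *groups* by linking sites at distance at most $\Delta$. A group is *small* if it has at most $M$ sites.

For a small group $B$ and $1\le i\le n$, define $D_i$ in three steps. Take all sites within distance $i\ell^2$ of $B$, add every piece within distance $4$ of them, and then add every site within distance $1$ of the result. Put $Y_i=W\cap\partial D_i$ and

$$\Sigma_i=1_{Y_i}A\big(G_{X\cap D_i}-G_{(X\cap D_i)\setminus B}\big)A1_{Y_i}.$$

This is the change that $B$ causes in the self-energy on the boundary of $D_i$. By (3), its rank is at most $M$.

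We say that $B$ is *neutralized* if $\|\Sigma_n\|\le\eta$. To pass to stage $k+1$, remove all neutralized groups from $Z_k$ and add their domains $D_n$ to $F_k$.

The following properties hold by induction on $k$.

**(G1)** $F_k\cap Z_k=\emptyset$, and the pieces of $F_k$ have diameter at most $\ell_k$.

**(G2)** $D_i$ lies within distance $i\ell^2+\ell+5$ of $B$. The sites of $D_i$ adjacent to $\partial D_i$ are free, and so are the sites outside $D_i$ within distance $2$ of it.

**(G3)** The events $a\in Z_k$ and $a\in F_k$ depend only on the randomness within distance $\ell_k$ of $a$.

Indeed, (G2) follows from (G1) and the definition of $D_i$. Each $D_n$, together with its boundary and the pieces linked to it, lies within distance $r$ of its group, while distinct groups are more than $\Delta$ apart. Then (G1) and (G3) pass to stage $k+1$ because $2r+(M+1)\Delta+\ell\le\ell_{k+1}$.

### C. Decay between free sites

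Call $S\subset W\setminus Z_k$ *admissible* at stage $k$ if $S\cap F_k=X\cap F_k$. The occupation of the free sites is arbitrary.

**Lemma 5.** *For every admissible $S$, the restriction of $G_S$ to the free sites has norm at most $\ell_k$. For free $a,a'$,*

$$|G_S(a,a')|\le\ell_k\exp\big(\ell_k-m|a-a'|/2\big).\tag{6}$$

*Proof.* Give length zero to lattice edges with an endpoint in $F_k$, and length one to all others. Let $\rho_k$ be the resulting pseudodistance. We claim that, for bounded $\varphi$ with $|\varphi(a)-\varphi(a')|\le m\rho_k(a,a')$,

$$\|1_{F_k^c}e^\varphi G_Se^{-\varphi}1_{F_k^c}\|\le C_k,\qquad\frac1{C_k}=\frac\sigma2-\sum_{j<k}e^{-\ell_j}\ge\frac\sigma4.\tag{7}$$

For $k=0$ we have $E-H_S\ge\sigma$, and conjugation by $e^\varphi$ changes $H_S$ by at most $2d(e^m-1)\le\sigma/2$ in norm. This gives (7).

Now let $S$ be admissible at stage $k+1$. Then $S^0=S\setminus Z_k$ is admissible at stage $k$. Let $\hat G$ and $\hat G^0$ be the restrictions of $G_S$ and $G_{S^0}$ to $S\setminus F_{k+1}$. By (2) and (G2),

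$$\hat G^{-1}=(\hat G^0)^{-1}-\Sigma,$$

where $\Sigma$ is the direct sum of the matrices $1_S\Sigma_n1_S$ of the neutralized groups. Thus $\|\Sigma\|\le\eta$.

A nonzero entry of $\Sigma$ joins two sites connected through some $D_n$, and these are at $\rho_{k+1}$-distance zero. So $\Sigma$ commutes with $e^\varphi$. Since $\rho_{k+1}\le\rho_k$, the Neumann series gives (7) with $C_{k+1}=C_k/(1-\eta C_k)$.

It remains to show that

$$\rho_k(a,a')\ge c_k|a-a'|-\ell_k,\qquad c_k=1-\sum_{j<k}\ell_j^{-1}\ge\tfrac12.$$

This is clear for $k=0$. For the induction step, cut a path from $a$ to $a'$ each time it first reaches distance $\Delta'=\lfloor\Delta/4\rfloor$ from the previous cut. There are at least $|a-a'|/\Delta'-1$ complete segments.

Each segment comes within distance $r$ of at most one group. Its new zero-length edges therefore lie in at most $M$ cubes of radius $r$. Skip from the first to the last visit of each such cube. At most $M+1$ subpaths remain, with total displacement at least $\Delta'-2rM$. So the segment has $\rho_{k+1}$-length at least

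$$c_k(\Delta'-2rM)-(M+1)\ell\ge c_{k+1}\Delta'.$$

Summing over segments proves the bound. Finally, take $\varphi=0$ and $\varphi=m\rho_k(\cdot,a')$ in (7), and use $4/\sigma\le\ell_0$. $\blacksquare$

The lemma also applies to $(X\cap D_i)\setminus B$. By (G2), adding the occupied frozen sites outside $D_i$ makes this set admissible without coupling anything to it.

### D. Removing resonances one at a time

Expose $W$ first. At each stage, expose $X$ in $D_1,D_2,\dots,D_n$ in turn, for every small group.

When a shell $D_{i+1}\setminus D_i$ is reached, its free sites have not been exposed. To see this, note that a site exposed at stage $j<k$ lies within $\ell_{j+1}$ of a site $z\in Z_j$ of the group then treated. If $z$ has been neutralized, at stage $j$ or later, the exposed site is frozen. Otherwise it is within $\ell_k$ of $Z_k$, and the shell is not. Conditionally on the past, the free sites of $W$ in the shell are therefore occupied independently with probability $p_2$.

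**Lemma 6.** *Given the earlier stages, a small group fails to be neutralized with probability at most $Me^{-\ell}$.*

*Proof.* Let $N_i\le M$ be the number of eigenvalues of $\Sigma_i$ of modulus greater than $\eta$. We show that $N_{i+1}\le N_i$ always, and that the inequality is strict with conditional probability at least $\ell^{-2d-1}$ whenever $N_i>0$.

This suffices. Split the $n-1$ steps into $M$ runs of $\ell^{2d+2}$ steps each. A positive count survives a run unchanged with probability at most $e^{-\ell}$.

*Step 1: a recursion.* Put

$$S=(X\cap D_{i+1})\setminus B,\qquad\Gamma=1_{Y_i}G_S1_{Y_i},\qquad T=1_{Y_{i+1}}AG_S1_{Y_i}.$$

Apply (2) with $S_2$ the occupied part of the shell, once with $B$ and once without it. This gives

$$\Sigma_{i+1}=T\,\Sigma_i(1-\Gamma\Sigma_i)^{-1}T^T.$$

Lemma 5 yields $\|\Gamma\|\le\ell$. The entries of $T$ involve free sites at least $\ell^2/2$ apart, and $m\ge\ell^{-1/2}$. So (6) yields $\|T\|\le\eta^2$.

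Write $\Sigma_i=U\Theta U^T+\Sigma'$. Here $\Theta$ is the diagonal matrix of the $N_i$ large eigenvalues, the columns of $U$ are their orthonormal eigenvectors, and $\|\Sigma'\|\le\eta$. Set $\Omega=(1-\Gamma\Sigma')^{-1}$, so that $\|\Omega\|\le2$ and $\|\Omega\Gamma-\Gamma\|\le2\ell^2\eta$. The factorization $1-\Gamma\Sigma_i=(1-\Gamma\Sigma')(1-\Omega\Gamma U\Theta U^T)$ gives

$$\Sigma_{i+1}=T\Sigma'\Omega T^T+T\Omega^TU\,\Xi^{-1}U^T\Omega T^T,\qquad\Xi=\Theta^{-1}-U^T\Omega\Gamma U.$$

The first term has norm at most $\eta/2$, and the second has rank at most $N_i$. Hence $N_{i+1}\le N_i$.

Suppose $N_{i+1}=N_i>0$. Then the $N_i$-th singular value of the second term is at least $\eta/2$. It is also at most $4\|T\|^2/\|\Xi\|$, so $\|\Xi\|\le8\eta^3$. Let $f$ be the first column of $U$ and $\lambda$ its eigenvalue. We conclude that

$$N_{i+1}=N_i>0\quad\Longrightarrow\quad\big|\langle f,G_Sf\rangle-\lambda^{-1}\big|\le3\ell^2\eta.\tag{8}$$

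Both $f$ and $\lambda$ are known before the shell is exposed.

*Step 2: one vacancy destroys the tuning.* Choose $v\in Y_i$ with $|f(v)|\ge|Y_i|^{-1/2}\ge1/\operatorname{poly}(\ell)$. Let $\mathcal V$ consist of the sites of $W\setminus D_i$ within distance $2$ of $D_i$ and within distance $\ell^2/2$ of $v$. These are free sites of the shell, and $|\mathcal V|\le(\ell^2+1)^d$.

Consider any configuration of the shell with $v\in X$, and put $u=G_Sf$. Then

$$f(v)=Eu(v)-\sum_{y\sim v}u(y),\qquad u|_{D_i}=G_{S\cap D_i}A1_{Y_i}u.$$

Substitute the second identity into the first for the neighbors of $v$ in $D_i$. Lemma 5 bounds the resulting coefficients. It also bounds by $\eta$ the total contribution of the sites of $Y_i$ outside $\mathcal V$. Therefore

$$|f(v)|\le\operatorname{poly}(\ell)\max_{\mathcal V}|u|+\eta.$$

So some occupied $y\in\mathcal V$ has $|u(y)|\ge1/\operatorname{poly}(\ell)$. By (3), emptying $y$ changes $\langle f,G_Sf\rangle$ by

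$$\frac{u(y)^2}{|G_S(y,y)|}\ge\frac1{\operatorname{poly}(\ell)}>6\ell^2\eta.$$

The two configurations cannot both satisfy the inequality in (8).

Let $\mathcal D$ be the event $N_{i+1}<N_i$. Every configuration with $v\in X$ either lies in $\mathcal D$ or enters $\mathcal D$ when one site of $\mathcal V$ is emptied. Emptying a site multiplies the probability of a configuration by $(1-p_2)/p_2\ge\ell^{-1/2}$. Hence

$$p_2\le\mathbb P(\mathcal D)\big(1+|\mathcal V|\ell^{1/2}\big),$$

which gives $\mathbb P(\mathcal D)\ge\ell^{-2d-1}$. $\blacksquare$

**Lemma 7.** *For $k\ge1$ and every site $a$, $\mathbb P(a\in Z_k)\le e^{-\ell_{k-1}/2}$.*

*Proof.* Let $\pi_k=\sup_a\mathbb P(a\in Z_k)$. Assume $\pi_k\le\ell_{k+1}^{-d-1}$, which holds for $k=0$ by Lemma 4.

If $a\in Z_{k+1}$, its group at stage $k$ either is small and failed, or is not small. In the second case there are $M$ active sites within distance $M\Delta$ of $a$. Among them, $j=\lceil\ell/5^d\rceil$ are pairwise more than $2\ell$ apart. By (G3) and Lemma 6,

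$$\pi_{k+1}\le Me^{-\ell}+(\ell_{k+1}^d\pi_k)^j\le e^{-\ell/2}\le\ell_{k+2}^{-d-1}.\qquad\blacksquare$$

### E. The interior of a frozen piece

Inside a piece, $G_S$ can be arbitrarily large, because $E$ may be close to a molecular energy. A wave arriving from outside is nevertheless controlled. The reason is integrality, used as in Lück's approximation theorem [24].

**Lemma 8.** *Let $P$ be a piece of $F_k$, and let $(E-H_X)u=0$ on $X\cap(P\cup\partial P)$. Let $u_*$ be the maximum of $|u|$ over the free sites within distance $2$ of $P$. Then $\max_P|u|\le\exp(C\ell_k^{2d})\,u_*$, where $C=C(d)$.*

*Proof.* Put $N=(\ell_k+1)^d\ge|P|$, $h=H_{X\cap P}$ and $J=1_{X\cap P}A1_{X\cap\partial P}$. Denote the restrictions of $u$ by $u_P$ and $u_\partial$.

We have $u_P=(E-h)^{-1}Ju_\partial$. By the Cayley–Hamilton theorem, $u_P$ lies in the range of the integer matrix

$$\mathcal O=(J,\ hJ,\ \dots,\ h^{N-1}J).$$

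The equations on $\partial P$ bound the entries of $J^Tu_P$ by $4du_*$. Iterating the identity

$$J^Th^ju_P=EJ^Th^{j-1}u_P-J^Th^{j-1}Ju_\partial$$

gives $\|\mathcal O^Tu_P\|\le e^{CN}u_*$.

Also $\|\mathcal O\|\le e^{CN}$. The product of the nonzero eigenvalues of $\mathcal O\mathcal O^T$ is a positive integer, and there are at most $N$ of them. Every nonzero singular value of $\mathcal O$ is therefore at least $e^{-CN^2}$. Since $u_P$ is orthogonal to $\ker\mathcal O^T$, the claim follows. $\blacksquare$

### F. Proof of Theorem 1

From now on $X$ is the full configuration. For the cube $\Lambda$ of radius $L$ centered at $a$, define the set of bad energies

$$\mathcal B_{a,L}=\Big\{E\in I:\ \sum_{|a'-a|=L}G_{X\cap\Lambda}(a,a';E)^2>e^{-mL/2}\Big\}.$$

Poles of the sum count as bad. The sum is a rational function of degree at most $2|\Lambda|$, so $\mathcal B_{a,L}$ is a union of at most $2|\Lambda|$ open intervals.

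*One energy.* There is $c>0$ such that, for all large $L$,

$$\sup_{E\in I}\mathbb P(E\in\mathcal B_{a,L})\le e^{-L^c}.\tag{9}$$

To prove this, first let $E$ be transcendental, and choose $k$ with $\ell_k^{3d}\le L<\ell_{k+1}^{3d}$. By Lemma 7, $Z_k$ is empty except with probability $|\Lambda|e^{-\ell_{k-1}/2}\le e^{-L^c}$.

If $Z_k$ is empty, $X\cap\Lambda$ is admissible. Use (6), applying Lemma 8 in each variable that lies in a frozen piece. For $|a-a'|=L$ this gives

$$|G_{X\cap\Lambda}(a,a')|\le\exp(CL^{2/3}-mL/2),$$

so $E\notin\mathcal B_{a,L}$. Because $\mathcal B_{a,L}$ is open, Fatou's lemma extends (9) to algebraic $E$.

*All energies.* If two open intervals meet, one of them contains an endpoint or the midpoint of the other. Take two disjoint cubes of radius $L$. Condition on one of them, and apply (9) in the other at the at most $6|\Lambda|$ endpoints and midpoints. Then exchange their roles. This yields

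$$\mathbb P(\mathcal B_{a,L}\cap\mathcal B_{a',L}\ne\emptyset)\le12|\Lambda|e^{-L^c}.$$

By the Borel–Cantelli lemma, almost surely, for every $a$ and all large $L$,

$$\mathcal B_{a,L}\cap\mathcal B_{a',L}=\emptyset\qquad\text{whenever }2L<|a'-a|\le3L.\tag{10}$$

*Eigenfunctions.* We finish as von Dreifus and Klein do [25]. Let $\psi\ne0$ be a polynomially bounded solution of $H\psi=E\psi$ with $E\in I$ transcendental. In any cube $\Lambda$,

$$1_\Lambda\psi=G_{X\cap\Lambda}A1_{\Lambda^c}\psi.$$

Hence $E\notin\mathcal B_{a,L}$ implies that $|\psi(a)|$ is at most $e^{-mL/4}$ times a polynomial in $L+|a|$.

Choose $a$ with $\psi(a)\ne0$. Then $E\in\mathcal B_{a,L}$ for all large $L$. By (10), $E\notin\mathcal B_{a',L}$ for $2L<|a'-a|\le3L$. So $\psi$ decays exponentially.

Spectrally almost every energy admits a nonzero polynomially bounded solution [26]. The spectral measure in $I$ is therefore carried by the eigenvalues together with the algebraic numbers, a countable set. It is thus pure point. Negative energies follow by the sublattice symmetry. Part (b) follows from the last sentence of Lemma 4, after renaming $\theta$. $\blacksquare$

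## V. Analysis of the mobility edge

Theorem 1 holds for every $p\le1-\varepsilon$ with the same $\gamma$, so no monotonicity in $p$ has to be assumed. Part (a) shows that $p_c^Q(E)\to1$ as $|E|\to2d$. In particular, $p_c^Q(E)>p_c^C$ on an interval of energies. In three dimensions, part (b) gives

$$p_c^Q(E)\ge1-\big(g_0+o(1)\big)(6-|E|),\qquad|E|\to6.\tag{11}$$

This proves the limit suggested in Ref. [4] and adds a rate, in a region beyond the energies simulated there. Their last point, $p_c^Q(4.1)=0.638$, lies above the value $0.520$ on the line $1-g_0(6-E)$. The comparison is only indicative, since (11) is asymptotic.

To first order in the vacancy concentration, the single-vacancy scattering amplitude shifts the effective band edge by $(1-p)/g_0$. We therefore expect the slope in (11) to be optimal. We have not proved this, as it would require extended states.

The two theorems are compatible. A continuous part of the averaged DOS does not imply conduction, because the energies of localized states can vary continuously with the disorder. Theorem 2 says that molecular states do not exhaust the spectrum for any $p>p_c^C$. This is the premise on which Ref. [4] discards them before the multifractal analysis.

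## VI. Summary

Quantum site percolation on $\mathbb Z^d$ has an insulating phase on the infinite cluster. For every $p<1$ the spectrum near the band edges is pure point, and in three dimensions the mobility edge satisfies (11). The density of states acquires a continuous part exactly at the classical threshold, for site and bond percolation in every dimension $d\ge2$.

The arguments do not reach the transition itself. They give no information on extended states, on $\nu$, on the multifractal exponents, or on the mobility edge near $E=0$.
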